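# Components of Hurwitz stacks in bad characteristic

Claude

*Autonomous unpublished manuscript*

Let $G$ be a finite group. Over the complex numbers the families of curves with an action of $G$ are known once the quotient curve has large genus. For free actions they correspond to the elements of the Schur multiplier $H_2(G,\mathbf Z)$, by results of Livingston [Li] and Dunfield and Thurston [Du-Th]. Catanese, Lönne and Perroni [Ca-Lö-Pe] have treated actions with fixed points. The classification carries over to characteristic $p$ when $p$ does not divide the order of $G$, because the moduli stack then has a smooth and proper compactification ([De-Mu], [Ek2], [Ab-Co-Vi]). This paper is about the other primes. There even an unramified cover may have no separable limit, and it is not clear that a given component of the Hurwitz stack has any boundary points at all.

We will show that the complex answer survives with the $p$-part of the Schur multiplier removed. For every finite group and every prime we classify the tame covers up to deformation and the addition of trivial handles (1.5, 2.3). For $p$-solvable groups, and so for solvable groups in all characteristics, we prove that no handles need be added when the genus is large. This determines the irreducible components of the Hurwitz stack (3.7). It also follows, for every $G$, which complex components of large genus contain an unramified cover with good reduction at $p$ (4.1). I expect (3.7) to hold for all groups but have not been able to prove it.

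The earlier irreducibility results at such primes that I know of concern special covers. Ekedahl's theorem on $p$-adic monodromy [Ek1] deals with unramified abelian $p$-covers, and Achter and Pries [Ac-Pr] extend it to the $p$-rank strata. Christ, He and Tyomkin [Ch-He-Ty] remove the restriction on the characteristic from Fulton's theorem [Fu] on simply branched covers of the line. Our method is different. We make the covers into a group in which pulling back along a map of degree $n$ is multiplication by $n$. The Frobenius map then disposes of the $p$-part, and the rest is computed on Sylow subgroups. The deformation that proves the pullback formula is a variant of one used by Kollár and Tian [Ko-Ti] for 1-cycles on projective varieties.

## 0. Preliminaries

We put $k=\overline{\mathbf F}_p$, let $W$ be its ring of Witt vectors, and fix an embedding $W\subset\mathbf C$. This singles out a primitive $e$-th root of unity $\zeta_e\in k$ for each $e$ prime to $p$. We will pass freely to algebraically closed extensions of $k$, which does not affect irreducible components.

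**Definition 0.1.** i) A *cover* consists of a connected proper nodal curve $X$ with distinct smooth marked points $x_1,\dots,x_r$, a nodal curve $Y$ with an action of $G$, and an identification $Y/G=X$, subject to the following conditions. The action is free away from the nodes and marked points of $X$, and all stabilisers have order prime to $p$. The nodes of $Y$ are the points over the nodes of $X$. The stabiliser of a node preserves the two branches and acts on their tangent lines by inverse faithful characters.

ii) The *monodromy* at a point of $Y$ over $x_i$ is the generator of its stabiliser that acts on the tangent line by $\zeta_e$, where $e$ is the order of the stabiliser. These elements form a conjugacy class $C_i$, possibly trivial, and $c=(C_1,\dots,C_r)$ is the *type* of the cover.

iii) The *genus* of the cover is the arithmetic genus of $X$, and the cover is *connected* if $Y$ is. A node of $X$ is *free* if the stabilisers above it are trivial. The cover is *unramified* if $r=0$ and all nodes are free.

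In the terminology of [Ek2] we thus allow only cyclic admissible nodes. A cover will usually be denoted by its base $X$. Two points $y,y'$ with inverse monodromies, lying over distinct points of the base, may be *glued* by identifying $\gamma y$ with $\gamma y'$ for all $\gamma\in G$. If their stabilisers are trivial this creates a free node. The opposite operation will be called *cutting* the node.

Two covers are *equivalent*, $X\sim X'$, if they can be joined by connected families of covers. We let $\mathcal H_{g,c}(G)$ be the stack of connected covers of type $c$ with $X$ smooth of genus $g\ge2$, and we omit $c$ when $r=0$. It is of finite type, since the genus of $Y$ is fixed.

**Proposition 0.2.** *i) The versal deformation of a cover over $W$ is smooth. It is obtained from that of the pointed curve $X$ by extracting an $e$-th root of the parameter of each node with stabilisers of order $e$. In particular $\mathcal H_{g,c}(G)$ is étale over $\mathcal M_{g,r}$.*

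*ii) If $p$ does not divide $|G|$, the stack of all covers of given genus and type with stable base is smooth and proper over $W$.*

PROOF: See [We] for i) and [Ab-Co-Vi] or [Ek2] for ii). ∎

By i) every cover can be smoothed. The equivalence classes of connected covers of genus $g$ and type $c$ are therefore the irreducible components of $\mathcal H_{g,c}(G)_k$. Every cover also lifts to $W$, and the class of the lifting over $\mathbf C$ depends only on the class of the cover. Indeed, each component of the special fibre lies on just one component of the smooth stack over $W$, and the generic fibre of that component is geometrically irreducible as it has a $W$-point. In the situation of ii), lifting gives a bijection between classes in the two characteristics, by Zariski's connectedness theorem.

When $r=0$ we define the *Schur invariant* $s(X)\in H_2(G,\mathbf Z)$ as follows. Take a smooth complex cover in the lifted class, and push forward its fundamental class along the classifying map to $BG$. We will use the following result of Livingston ([Li], see also [Du-Th, §6]).

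**Theorem 0.3.** *Every element of $H_2(G,\mathbf Z)$ is the Schur invariant of a connected unramified complex cover. Two such covers have the same invariant iff they become equivalent after handles with trivial monodromy have been added.*

Finally, $M(G)$ will denote the subgroup of $H_2(G,\mathbf Z)$ consisting of the elements of order prime to $p$.

## 1. Sums of covers.

We begin with the operations that replace connected sums of surfaces. Let $h$ denote the trivial cover of an elliptic curve.

**Definition-Lemma 1.1.** *Let $X$ be a connected cover and $R$ any cover.*

*i) Join $X$ and $R$ by a free node. The class of the resulting connected cover depends only on the classes of $X$ and $R$. It will be denoted $X+R$.*

*ii) Any cover obtained by gluing two points of $X$ to a free node is equivalent to $X+h$.*

PROOF: Gluing can be done in families, so we may assume that both bases are smooth. The total space $Y$ of $X$ is then irreducible. In i) we have to choose a point of $Y$ and a point of the total space of $R$, up to the diagonal action of $G$. The second point may be taken on a fixed component, so the choices form an irreducible family.

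In ii) the choices form an open subset of $Y\times Y$. When the two points come together, the limit is $X$ with a nodal cubic attached, and the cover is trivial over the cubic. Smoothing the cubic gives $X+h$. ∎

Suppose that cutting some free nodes breaks the base of a cover into pieces $X,R_1,\dots,R_m$, and that the cover over $X$ is connected. Regluing first along a spanning tree shows that the cover is equivalent to $X+R_1+\dots+R_m+bh$ for some $b\geq0$. We will use this without further comment.

**Definition 1.2.** Connected covers $X$ and $X'$ are *stably equivalent*, $X\approx X'$, if $X+ah\sim X'+bh$ for some $a,b\ge0$. The set of stable classes of type $c$ is denoted $A_c(G)$, and $A(G)$ when $r=0$.

The sum makes $A(G)$ a commutative semigroup acting on each $A_c(G)$. Let $F$ be a connected cover made from the trivial cover of $\mathbf P^1$ by gluing pairs of points according to a set of generators of $G$. Then $X+F\approx X$ for every connected $X$, so $F$ is a zero element.

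For any unramified cover $R$ we write $[R]$ for the stable class of $F+R$. It is constant in connected families, and it is the sum of the classes of the normalised irreducible components of the base. A trivial cover has class zero, since its base can be deformed to a rational nodal curve [De-Mu].

The next lemma is the key to the computation of $A(G)$.

**Lemma 1.3.** *Let $X$ be an unramified cover with smooth base. Let $f\colon X'\to X$ be a finite map of degree $n$ from a smooth connected curve, and suppose that $f$ is separable or that $n=p$. If $X'$ is given the pulled back cover, then $[X']=n[X]$.*

PROOF: The extension of function fields is generated by one element $u$, so $(f,u)$ maps $X'$ birationally onto a curve $D\subset X\times\mathbf P^1$. We have $\mathcal O(D)=L\boxtimes\mathcal O(n)$ for a line bundle $L$ on $X$. Choose $L'$ such that $L'$ and $L\otimes L'$ are very ample, and take reduced divisors $E_1\in|L'|$ and $E_2\in|L\otimes L'|$. If $t_1,\dots,t_n$ are distinct points of $\mathbf P^1$, the reduced divisors
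$$D_1=D+E_1\times\mathbf P^1,\qquad D_2=X\times\{t_1,\dots,t_n\}+E_2\times\mathbf P^1$$
are linearly equivalent. The generic member of the pencil joining them is geometrically reduced.

After a finite base change $B\to\mathbf P^1$, with $B$ a connected curve, the normalisation of the generic member is a disjoint union of smooth geometrically connected curves. By the properness of the stack of stable maps [Ab-Oo], we may assume that these extend to families $Z_j\to B$ of nodal curves mapping to $X\times\mathbf P^1$. We give each fibre $Z_{j,b}$ the cover pulled back from $X$. Then $\sum_j[Z_{j,b}]$ is independent of $b$.

If $b$ lies over $D_i$, the pushforward of the cycle $\sum_jZ_{j,b}$ is $D_i$. As $D_i$ is reduced, each of its components is the birational image of exactly one component of the $Z_{j,b}$, and the other components are contracted. Any component that maps to a point of $X$ carries a trivial cover. The sum is therefore $[X']$ for $i=1$ and $n[X]$ for $i=2$. ∎

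**Proposition 1.4.** *$A(G)$ is a group, and it is killed by the largest divisor of $|G|$ that is prime to $p$. Conjugating a cover by the Frobenius automorphism of $k$ multiplies its class by $p^{-1}$.*

PROOF: Let $Y\to X$ be a connected unramified cover with smooth base. Its pullback to $Y$ is trivial, so $|G|[X]=0$ by (1.3). Thus $A(G)$ is a group killed by $|G|$.

Now let $Y^{(p)}\to X^{(p)}$ be the conjugate cover. Since $Y\to X$ is étale, it is the pullback of $Y^{(p)}\to X^{(p)}$ along the relative Frobenius map $X\to X^{(p)}$. Hence $[X]=p[X^{(p)}]$, and $A(G)$ is $p$-divisible. A $p$-divisible group of finite exponent has no $p$-torsion. ∎

**Theorem 1.5.** *For every finite group $G$ and every prime $p$, the Schur invariant is an isomorphism $A(G)\to M(G)$.*

PROOF: The Schur invariant is additive and vanishes on $h$ and $F$. It is thus a homomorphism on $A(G)$, and it takes values in $M(G)$ by (1.4).

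Let $\ell\neq p$ be a prime and $S$ a Sylow $\ell$-subgroup of $G$. By (0.2) and (0.3) the theorem holds for $S$. Inducing covers from $S$ to $G$ gives a homomorphism $A(S)\to A(G)$, compatible with $H_2(S,\mathbf Z)\to H_2(G,\mathbf Z)$. The image of the latter map is the $\ell$-part of $H_2(G,\mathbf Z)$ [Br, III.10]. This proves surjectivity.

Suppose next that $Y\to X$ is connected and unramified, with smooth base, and that $s(X)=0$. Put $X'=Y/S$. On lifting to $\mathbf C$ we see that the Schur invariant of the $S$-cover $Y\to X'$ is the transfer of $s(X)$. It is therefore zero, and this $S$-cover has class zero in $A(S)$. The $G$-cover that it induces is the pullback of $Y\to X$ to $X'$, so (1.3) gives $[G:S][X]=0$. Hence $\ell$ does not divide the order of $[X]$. This holds for every $\ell\ne p$, and (1.4) shows that $[X]=0$. ∎

## 2. Branch points.

We now allow an arbitrary type $c$, whose classes consist of elements of order prime to $p$. The first question is which types occur.

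**Proposition 2.1.** *There is a connected cover of type $c$, of some genus, iff the product of the $C_i$ is trivial in $G/[G,G]$.*

PROOF: Necessity is seen by lifting to $\mathbf C$. For sufficiency we may ignore connectedness, as we can add $F$.

Think of types as elements of the free commutative monoid on the conjugacy classes of elements of order prime to $p$, and write $\langle\sigma\rangle$ for the class of $\sigma$. The types that occur form a submonoid $\mathcal R$. Let $e$ be the largest divisor of $|G|$ prime to $p$. Cyclic covers of the line show that $\mathcal R$ contains $\langle\sigma\rangle+\langle\sigma^{-1}\rangle$ and $e\langle\sigma\rangle$. Let $Q$ be the quotient of the monoid in which $c$ and $c'$ are identified when $c+d=c'+d'$ for some $d,d'\in\mathcal R$. It is a group killed by $e$.

A type $c$ that vanishes in $Q$ belongs to $\mathcal R$. Indeed, $c+d\in\mathcal R$ for some $d\in\mathcal R$, so there is a cover of type $c+ed$. Its superfluous marked points come in groups of $e$ with the same class $\langle\sigma\rangle$. We remove each group by gluing it to a cover of type $e\langle\sigma^{-1}\rangle$.

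It remains to show that $Q\to G/[G,G]$ is injective. Let $S$ be a subgroup of order prime to $p$ and let $\sigma,\tau\in S$. By Riemann's existence theorem and (0.2 ii) there is an $S$-cover of the line with monodromies $\sigma,\tau,(\sigma\tau)^{-1}$. Hence $\sigma\mapsto\langle\sigma\rangle$ is a homomorphism $S\to Q$. Applied to cyclic subgroups, this shows that the $\ell$-part of $Q$ is generated by the classes of $\ell$-elements. It is thus the image of a Sylow $\ell$-subgroup $S$.

The map $S\to Q$ takes equal values on elements conjugate in $G$. By the focal subgroup theorem [Is, Ch. 5], the quotients of such elements generate $S\cap[G,G]$. So the $\ell$-part of $Q$ is a quotient of $S/(S\cap[G,G])$, which embeds in $G/[G,G]$. ∎

To compare two covers of the same type we need a way of regluing nodes that are not free.

**Lemma 2.2.** *Let $Z$ be a connected cover. Let $u,v,w$ be points of its total space, over three distinct marked points, with monodromies $\sigma,\sigma,\sigma^{-1}$. Let $Z_{uw}$ and $Z_{vw}$ be obtained by gluing $w$ to $u$ and to $v$ respectively, the remaining one of the three marked points being given the same number in both. Then $Z_{uw}+h\sim Z_{vw}+h$.*

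PROOF: Take the cyclic cover of $\mathbf P^1$, with group generated by $\sigma$, that has four totally ramified points $u',v',w',z$ with monodromies $\sigma^{-1},\sigma^{-1},\sigma,\sigma$. Induce it to $G$, glue $u',v',w'$ to $u,v,w$, and keep $z$ as a marked point. As the cross-ratio varies we get a connected family of covers.

When $u'$ and $w'$ come together, the line breaks into two lines meeting in a free node. After that node is cut, one line is a bridge from $u$ to $w$ and the other is a tail at $v$ carrying $z$. Contracting them gives $Z_{uw}$, so this member of the family is equivalent to $Z_{uw}+h$. In the same way we get $Z_{vw}+h$ when $v'$ and $w'$ come together. ∎

For commuting elements $\sigma,\tau$, let $\sigma\wedge\tau\in H_2(G,\mathbf Z)$ be the image of the fundamental class of the torus under the map $\mathbf Z^2\to G$ that they define. It is killed by the order of $\sigma$. We let $T_c\subset M(G)$ be the subgroup generated by the $\sigma\wedge\tau$ for which $\sigma$ lies in one of the $C_i$.

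**Theorem 2.3.** *Let $G$ be any finite group and $c$ a type whose product is trivial in $G/[G,G]$. Then $A_c(G)$ is a principal homogeneous space under $M(G)/T_c$. Two connected covers of type $c$ are stably equivalent iff their liftings to $\mathbf C$ are.*

PROOF: The set $A_c(G)$ is non-empty by (2.1), and $A(G)=M(G)$ acts on it. Choose $\sigma_i\in C_i$.

We first show that the action is transitive. Let $X$ and $X'$ be connected covers of type $c$. By (2.1) there is a connected cover $X''$ whose type consists of the inverse classes. Join $X$ and $X'$ to $X''$ by one free node each. Over the $i$-th marked points of $X$, $X'$ and $X''$ choose points $u_i,v_i,w_i$ with monodromies $\sigma_i,\sigma_i,\sigma_i^{-1}$. Gluing every $w_i$ to $u_i$ gives $X'+R$, and gluing every $w_i$ to $v_i$ gives $X+R'$, where $R$ and $R'$ have no marked points. Applying (2.2) $r$ times gives $X'+R\approx X+R'$. As $A(G)$ is a group, $X$ and $X'$ lie in the same orbit.

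Next we show that $T_c$ acts trivially. Let $\tau$ commute with $\sigma=\sigma_i$. Let $R$ be induced from the cyclic cover of the line with two totally ramified points $v,w$ of monodromies $\sigma,\sigma^{-1}$. Apply (2.2) to $X+R$ and the points $u_i,v,\tau w$. Gluing $\tau w$ to $u_i$ gives $X+h$. Gluing it to $v$ gives $X+T$, where $T$ is a cover of a nodal cubic. A complex smoothing of $T$ is a torus, on which the vanishing cycle has monodromy $\sigma^{\pm1}$ and a transversal cycle has monodromy $\tau^{\pm1}$ times a power of $\sigma$. So $s(T)=\pm\sigma\wedge\tau$, and this element fixes the class of $X$.

Finally we recall the topological invariant of [Ca-Lö-Pe, §2.1]. Fix loops in $BG$ representing the $\sigma_i$. Given a smooth complex cover, remove discs around the marked points and choose homotopies from the boundary circles to these loops. The fundamental class then gives an element of $H_2(BG,\coprod_iS^1)$, a group that contains $H_2(G,\mathbf Z)$. Changing the $i$-th homotopy adds an element $\sigma_i\wedge\tau$, so the class is well defined modulo $T_c$. It is constant in families, and adding an unramified cover $R$ adds $s(R)$ to it.

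It follows that if the liftings of $X$ and $X+R$ are stably equivalent, then $s(R)\in T_c$. This shows that the stabiliser of $X$ is exactly $T_c$. Together with transitivity it also gives the last statement. ∎

## 3. Reaching the boundary.

To pass from stable classes to components we must show that handles can be removed, which means finding suitable boundary points on every component.

**Definition 3.1.** The group $G$ has *enough handles* if, for each type $c$, every connected cover of type $c$ and sufficiently large genus is equivalent to $X+h$ for some connected cover $X$.

Let us call a set of nodes *non-separating* if the base remains connected when all of them are cut.

**Lemma 3.2.** *A connected cover with a non-separating set of $|G|$ free nodes is equivalent to $X+h$ for some connected cover $X$.*

PROOF: Cut all these nodes. The total space then has at most $|G|$ connected components. Restore the nodes one at a time, each time choosing one that lowers the number of components. After at most $|G|-1$ steps the total space is connected. So at least one of the nodes can be cut without disconnecting the original cover, and (1.1 ii) applies. ∎

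The next lemma rests on a pigeonhole argument of the kind used in [Du-Th, 6.16].

**Lemma 3.3.** *Let $N$ have order prime to $p$. An $N$-cover of a smooth curve of genus $m|N|$ with one marked point is equivalent to a cover with a non-separating set of $m$ free nodes.*

PROOF: We first work over $\mathbf C$. The surface contains $m$ disjoint subsurfaces of genus $n=|N|$, each with one boundary circle and missing the marked point. Cut one of them along $n$ disjoint circles so as to get a sphere with holes. Let $\gamma_1,\dots,\gamma_n$ be standard loops around one copy of each circle. Two of the $n+1$ products $\gamma_1\cdots\gamma_j$, $0\le j\le n$, have the same monodromy, so some $\gamma_{i+1}\cdots\gamma_j$ has trivial monodromy. This loop is freely homotopic to a simple closed curve, which is not homologous to zero and hence does not separate the subsurface. Pinching one such curve in each subsurface gives the required nodes.

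By (0.2 ii) the classes in the two characteristics correspond, and a cover with such nodes can be reduced modulo $p$. The nodes persist in the reduction and remain free and non-separating. ∎

We will now argue by induction on the group. Let $N$ be normal in $G$, put $\bar G=G/N$, and let $\bar c$ be the image of $c$. Dividing by $N$ gives a map $\mathcal H_{g,c}(G)\to\mathcal H_{g,\bar c}(\bar G)$, which is étale by (0.2). A component $Z$ of the source therefore dominates a component $\bar Z$ of the target.

Suppose we are given a $\bar G$-cover with stable base in the class $\bar Z$. It is the special fibre of a $\bar G$-cover $\bar Y\to X$ over a complete discrete valuation ring $\Lambda$, with algebraically closed residue field, whose generic point maps to the generic point of $\bar Z$. After a finite extension of $\Lambda$, the generic fibre is $Y_\eta/N$ for a cover $Y_\eta$ in $Z$. We will call this a *degeneration of $Z$ over the given $\bar G$-cover*. If $Y_\eta$ extends to a cover over $\Lambda$, its special fibre is a connected cover in the class $Z$.

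**Proposition 3.4.** *If $N$ has order prime to $p$ and $\bar G$ has enough handles, then so has $G$.*

PROOF: Put $m=|G||N|$. For large $g$ the class $\bar Z$ contains a cover $X_0+X_1$, where $X_0$ and $X_1$ are smooth, $X_1$ has genus $m$ and no marked points, and the $\bar G$-cover is trivial over $X_1$. Take a degeneration of $Z$ over it.

The curve $\bar Y$, marked by the points above the $x_i$, is stable. By (0.2 ii) the $N$-cover $Y_\eta\to\bar Y_\eta$ extends to an $N$-cover $Y\to\bar Y$ after a finite extension of $\Lambda$. The action of $G$ extends to $Y$ by the uniqueness of stable models. Its stabilisers are extensions of stabilisers in $\bar G$ by stabilisers in $N$. They therefore have order prime to $p$, are trivial at the generic points of the special fibre, and do not exchange branches. As the nodes are smoothed equivariantly, the two characters at each node are inverse to each other [Ek2, §2]. Thus $Y\to X$ is a cover.

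Over $X_1$ its special fibre is induced from an $N$-cover, ramified at most over the point of attachment. Deform this $N$-cover as in (3.3), keeping it glued to the part over $X_0$. We obtain a cover in the class $Z$ with a non-separating set of $|G|$ free nodes, and (3.2) applies. ∎

When $N$ is a $p$-group there is no properness to appeal to, and covers really can be lost under specialisation. We will show by counting that, for suitable degenerations in large genus, none are lost.

Let $V$ be an $\mathbf F_p[\bar G]$-module of dimension $d$. For a connected $\bar G$-cover $\bar Y\to X$, all of whose nodes are free, let $\mathcal X$ be the stack quotient of $\bar Y$ by $\bar G$. The module $V$ defines a local system on $\mathcal X$, and we put $\rho(X)=\dim_{\mathbf F_p}H^1(\mathcal X,V)$.

**Lemma 3.5.** *i) $H^2(\mathcal X,V)=0$. If $X$ is smooth of genus $g$, then $\rho(X)\le d(g+r)$.*

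*ii) For a family of such covers over $\Lambda$ with smooth generic fibre, the specialisation map from $H^1$ of the special fibre to $H^1$ of the geometric generic fibre is injective.*

*iii) If $B_m$ is the trivial cover of an irreducible rational curve with $m$ nodes, then $\rho(X+B_m)=\rho(X)+md$.*

PROOF: Let $\pi\colon\bar Y\to X$ be the projection and put $E=(\pi_*\mathcal O_{\bar Y}\otimes V)^{\bar G}$. As the stabilisers have order prime to $p$, we have $H^i(\mathcal X,V\otimes\mathcal O)=H^i(X,E)$. Frobenius minus the identity is surjective on these finite-dimensional spaces, and the $\mathbf F_p$-dimension of its kernel is at most their dimension. The Artin–Schreier sequence now gives $H^2(\mathcal X,V)=0$ and $\rho(X)\le h^1(E)$.

If $X$ is smooth, then $\pi^*E$ contains $V\otimes\mathcal O(-\pi^*\sum x_i)$, so that $\deg E\ge-dr$. We also have $h^0(E)\le d$. The Riemann–Roch theorem gives $h^1(E)\le d(g+r)$, which proves i).

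In ii), a torsor on the special fibre extends uniquely over $\Lambda$. If it is trivial on the geometric generic fibre, it has a section over the generic fibre after a finite extension of $\Lambda$. The total space of the family is normal, so the section extends.

Part iii) follows from the Mayer–Vietoris sequence and $H^1(B_m,V)=V^m$. ∎

**Proposition 3.6.** *If $N=V$ is an elementary abelian $p$-group and $\bar G$ has enough handles, then so has $G$.*

PROOF: For a component $\bar Z$ of genus $g$, let $\rho(\bar Z)$ be the value of $\rho$ at its geometric generic point, and put
$$\delta(\bar Z)=d(g+r)-\rho(\bar Z).$$
By (3.5 i) this is a non-negative integer. By (3.5 ii) and iii) we have $\delta(\bar Z+h)\le\delta(\bar Z)$.

Since $\bar G$ has enough handles, every component of large genus has the form $\bar Z_0+nh$, where $\bar Z_0$ is one of the finitely many components of some fixed genus. Along each of these finitely many sequences $\delta$ is eventually constant. Put $m=|G|$. For all large $g$ we may then write $\bar Z=\bar Z'+mh$ with $\delta(\bar Z)=\delta(\bar Z')$.

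Let $X'$ be the geometric generic member of $\bar Z'$, and take a degeneration of $Z$ over $X'+B_m$. We have
$$\rho(X'+B_m)=\rho(\bar Z')+md=\rho(\bar Z),$$
so the injection of (3.5 ii) is a bijection.

The stabilisers of $Y_\eta$ have order prime to $p$ and hence meet $V$ trivially. Thus $Y_\eta$ is a lifting to $G$ of the $\bar G$-torsor $\bar Y_\eta\to\mathcal X_\eta$. On any geometric fibre the obstruction to such a lifting lies in $H^2(\mathcal X,V)=0$, and the isomorphism classes of liftings form a principal homogeneous space under $H^1(\mathcal X,V)$. Liftings on the special fibre extend over $\Lambda$. The resulting map to the liftings on the geometric generic fibre is compatible with the bijection of cohomology groups, so it is itself a bijection.

Hence $Y_\eta$ extends to a $G$-torsor over $\mathcal X$, after a finite extension of $\Lambda$. Its special fibre is a cover in the class $Z$ in which the $m$ nodes of $B_m$ are free, and (3.2) applies. ∎

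Recall that $G$ is *$p$-solvable* if each of its composition factors has order $p$ or order prime to $p$. We can now prove the main result.

**Theorem 3.7.** *Let $G$ be a $p$-solvable group and $c$ a type whose product is trivial in $G/[G,G]$. For all sufficiently large $g$, the irreducible components of $\mathcal H_{g,c}(G)$ in characteristic $p$ form a principal homogeneous space under $M(G)/T_c$. Two of its points lie on the same component iff their liftings to $\mathbf C$ do. For $r=0$ the Schur invariant is a bijection from the set of components to $M(G)$.*

PROOF: The trivial group has enough handles, because $\mathcal M_{g,r}$ is irreducible. A minimal normal subgroup of a $p$-solvable group is either of order prime to $p$ or an elementary abelian $p$-group. By (3.4), (3.6) and induction, $G$ has enough handles.

Adding $h$ therefore maps the set of components in genus $g$ onto the set in genus $g+1$, once $g$ is large. These sets are finite, so the maps are eventually bijective. From that point on each set is identified with $A_c(G)$, and the theorem follows from (1.5) and (2.3). ∎

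**Remark:** i) The proof gives no explicit bound for $g$, since we do not know when $\delta$ becomes constant. It says nothing about a base of small genus, such as the projective line.

ii) The conclusion holds for any group with enough handles. By (3.4) and (3.6), the general case is reduced to groups without non-trivial normal $p$-solvable subgroups. For those groups I cannot exclude further components, which would merge with the known ones only after handles had been added.

## 4. Some consequences and examples

We restrict ourselves here to unramified covers. The first consequence needs no assumption on the group. For large $g$ the components of $\mathcal H_g(G)_{\mathbf C}$ are classified by their Schur invariants [Du-Th, §6].

**Corollary 4.1.** *Let $G$ be any finite group and let $g$ be sufficiently large. A component of $\mathcal H_g(G)_{\mathbf C}$ contains a lifting of an unramified cover of a smooth curve in characteristic $p$ iff its Schur invariant has order prime to $p$.*

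PROOF: By (1.5) the invariants of such liftings lie in $M(G)$, and each element of $M(G)$ occurs in some genus. Adding handles and smoothing shows that it occurs in every larger genus, and $M(G)$ is finite. ∎

**Corollary 4.2.** *Let $G$ be solvable. There is a $g_0$ such that for all $g\ge g_0$ and all primes $p$, the number of geometric components of $\mathcal H_g(G)$ in characteristic $p$ is the prime-to-$p$ part of the order of $H_2(G,\mathbf Z)$. In particular, if $H_2(G,\mathbf Z)=0$, all fibres of $\mathcal H_g(G)$ over $\operatorname{Spec}\mathbf Z$ are geometrically irreducible.*

PROOF: At the primes not dividing $|G|$ the components are those over $\mathbf C$. At each of the finitely many other primes we apply (3.7). ∎

We also know the action of Frobenius on the components, and so we can count covers over finite fields. For a smooth, proper, geometrically connected curve $X$ over $\mathbf F_q$, let $n_G(X)$ be the number of continuous homomorphisms $\pi_1(X)\to G$ that are surjective on the geometric fundamental group, divided by $|G|$.

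**Corollary 4.3.** *Let $G$ be $p$-solvable and fix a sufficiently large $g$. As $q$ tends to infinity through powers of $p$, the average of $n_G(X)$ over the curves of genus $g$, weighted by $1/|\mathrm{Aut}\,X|$, is*
$$\#\{a\in H_2(G,\mathbf Z):(q-1)a=0\}+O(q^{-1/2}).$$

PROOF: The average is the quotient of the weighted numbers of $\mathbf F_q$-points of $\mathcal H_g(G)$ and $\mathcal M_g$. Both stacks are smooth of dimension $3g-3$. By the Lang–Weil estimate, the quotient is the number of geometric components of $\mathcal H_g(G)$ fixed by Frobenius, up to $O(q^{-1/2})$. By (3.7) and (1.4) these correspond to the elements of $M(G)$ killed by $q-1$. Any element of $H_2(G,\mathbf Z)$ killed by $q-1$ lies in $M(G)$. ∎

Thus the formula has the same shape whether or not $p$ divides the order of $G$.

**Example:** i) The Schur multiplier of $S_4$ has order 2. In large genus the unramified $S_4$-covers form two families in every characteristic other than 2, including characteristic 3, and a single family in characteristic 2.

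ii) Let $H$ be $p$-solvable, let $V$ be a finite $\mathbf F_p[H]$-module, and put $G=V\rtimes H$. The map $M(G)\to M(H)$ is an isomorphism. In large genus there is therefore exactly one component of $\mathcal H_g(G)$ over each component of $\mathcal H_g(H)$. In other words, monodromy acts transitively on the classes in $H^1(X,V)$ that give connected $G$-covers. For $H=1$ this also follows from [Ek1].

iii) The Schur multiplier of $A_6$ has order 6. There are three stable classes of unramified $A_6$-covers in characteristic 2, two in characteristic 3, and six in characteristic 5. This group is not $p$-solvable for any of these primes, so here our results give only lower bounds for the number of components.
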